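\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Stable shrinkers and unavoidable singularities]{Stable shrinkers are the only unavoidable singularities of the harmonic map heat flow into spheres in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

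\begin{document}

\begin{abstract}
We consider the heat flow of harmonic maps from $\R^3$ into $\Sp^n$, $n\ge3$, for smooth data of arbitrary size and without symmetry. We construct a compactly supported external field, arbitrarily small in the scale-invariant norm attached to Struwe's monotonicity formula, with the following effect. Either the solution is global, or it blows up at finitely many points at the type I rate, and all its blowup limits are smooth shrinkers which are linearly stable up to an arbitrarily small error. The field vanishes near the singular points. For $n\ge5$ the first alternative always holds, so that blowup can be prevented for all data. For $n=3$ and data of nonzero degree the second one holds.
\end{abstract}

\maketitle

\section{Introduction}

For maps $u:\R^3\times[0,T)\to\Sp^n\subset\R^{n+1}$, the harmonic map heat flow is the energy-supercritical equation
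\begin{equation}\label{HMHF}
\partial_tu=\Delta u+|\nabla u|^2u .
\end{equation}
Smooth solutions can break down in finite time \cite{CG,CD}. Struwe's monotonicity formula \cite{St} singles out the \emph{shrinkers} $U(x/\sqrt{T-t})$ as candidates for the blowup profile.

The corotational class is well studied. It contains infinitely many shrinkers \cite{Fan}, and the numerical work of Biernat and Bizo\'n \cite{BB} indicates that generic blowup selects the stable one. A stable corotational shrinker $\R^d\to\Sp^d$ was obtained in \cite{BD,BDS} for $d=3$, and by Angerer, Kistner and Sch\"orkhuber \cite{AKS} for $d\in\{4,5,6\}$; see \cite{Wi} for perturbed spheres. These theorems describe symmetric solutions near one profile. Behind them lies the expectation that stable shrinkers account for all singularities that cannot be perturbed away.

For large data without symmetry, even the type of blowup is in question. A blowup limit may have point singularities, and energy may concentrate along curves \cite{LWbook}. Type II blowup along a circle does occur for maps into $\Sp^2\subset\Sp^n$ \cite{DPPW}. For mean curvature flow, Colding and Minicozzi \cite{CM} proposed to remove unstable singularities by perturbing the flow shortly before they form; perturbations of the initial data were treated later, see \cite{CCMS}. Zhang \cite{Zh} and Boling, Kelleher and Streets \cite{BKS} developed the corresponding stability theory for smooth shrinkers of \eqref{HMHF}. In two dimensions, Xiang \cite{Xi} prevents corotational blowup for a class of data by boundary control. The aim of this paper is to carry out a program of the type proposed in \cite{CM} for \eqref{HMHF}, with no assumption on the singularities.

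\subsection{The main results}

We perturb \eqref{HMHF} by an external field:
\begin{equation}\label{EQ}
\partial_tu=\Delta u+|\nabla u|^2u+P_uH,\qquad u(\cdot,0)=u_0,
\end{equation}
where $P_uH=H-(H\cdot u)u$. A \emph{control} is a compactly supported function $H:\R^3\times(0,\infty)\to\R^{n+1}$ which is smooth in $x$ and piecewise smooth in $t$. We always assume $\nabla u_0\in H^k(\R^3)$ for all $k$. The solution then exists up to a maximal time $T$, and $\nabla u$ is unbounded if $T<\infty$.

For a \emph{center} $z=(x_z,t_z)$ put $s=t_z-t$ and
\[
\omega_z(x,t)=(4\pi)^{-3/2}s^{-1/2}e^{-|x-x_z|^2/4s}\,\mathbf 1_{s>0},
\qquad
\|H\|_*^2=\sup_z\iint|H|^2\omega_z\,dx\,dt .
\]
This norm is scale invariant. Its square bounds the total error, summed over all scales, that $H$ causes in the monotonicity formula.

Let $\av{g}=(4\pi)^{-3/2}\int g\,e^{-|y|^2/4}dy$, and let $(\cdot,\cdot)$ and $\|\cdot\|$ be the associated $L^2$ product and norm. For $U:\R^3\to\Sp^n$ and fields $V$ tangent to $\Sp^n$ along $U$, set $\Delta_\gamma=\Delta-\frac12y\cdot\nabla$ and
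\[
E(U)=\av{|\nabla U|^2},\qquad \Rc(U)=\Delta_\gamma U+|\nabla U|^2U,\qquad JV=-P_U\Delta_\gamma V-|\nabla U|^2V .
\]
By a \emph{shrinker} we mean a nonconstant smooth solution of $\Rc(U)=0$ with $|\nabla U|\lesssim1+|y|$. Translations in time and space produce the eigenfields
\[
X_0=y\cdot\nabla U,\quad X_i=\partial_iU,\qquad JX_j=-\mu_jX_j,\qquad \mu_0=1,\quad\mu_1=\mu_2=\mu_3=\tfrac12 .
\]
A shrinker is \emph{$\eps$-stable} if $J\ge-\eps$ on the orthogonal complement of $X_0,\dots,X_3$. For $\eps=0$ this is linear stability modulo symmetries, with respect to all perturbations.

\begin{theorem}\label{Th1}
Let $n\ge3$. There is $M_0=M_0(n)$ with the following property. For every $u_0$ and every $\eps\in(0,\frac1{100}]$ there is a control $H$ with $\|H\|_*\le\eps$ such that the solution of \eqref{EQ} either is global, or has $T<\infty$ and satisfies:
\begin{enumerate}
\item There are finitely many singular points $(x_0,T)$, and $H$ vanishes in a neighborhood of each.
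\item $\limsup_{t\to T}\sqrt{T-t}\,\|\nabla u(t)\|_{L^\infty}\le M_0$.
\item For every singular point, every sequence $t_k\to T$ has a subsequence along which $u(x_0+\sqrt{T-t_k}\,y,t_k)$ converges in $C^\infty_{\rm loc}$ to an $\eps$-stable shrinker $U$. Moreover, $E(U)<2$ and $|\nabla U|\lesssim(1+|y|)^{-1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Th2}
\begin{enumerate}
\item[(a)] Let $n\ge5$. For every $u_0$ and every $\eps>0$ there is a control with $\|H\|_*\le\eps$ for which the solution of \eqref{EQ} is global.
\item[(b)] Let $n=3$. There is an absolute constant $\eps_*>0$ such that $T<\infty$ whenever $u_0$ has nonzero degree and $\|H\|_*\le\eps_*$. For such data and $\eps\le\eps_*$, Theorem \ref{Th1} therefore yields blowup with properties \textup{(1)--(3)}.
\end{enumerate}
\end{theorem}

Part (b) adapts the classical topological blowup argument \cite{CD}. It shows that small controls cannot remove every singularity.

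\begin{remark}
By Proposition \ref{Stable}, $\eps$-stable shrinkers subconverge to linearly stable ones as $\eps\to0$. We do not classify the linearly stable shrinkers, we do not prove uniqueness of the limit in (3), and we leave open whether Theorem \ref{Th2}(a) holds for $n=4$. As in \cite{CM}, the perturbation acts at positive times and depends on the solution. We make no claim about perturbations of $u_0$ alone.
\end{remark}

\subsection{Outline of the proof and novelties}

We do not perturb a given singular solution, since removing one singularity may create others on smaller scales. Instead we fix a rule which acts at all places and scales. When the solution is almost stationary and unstable in some region, the rule applies a tiny push there, which we call a \emph{move}. The instability amplifies the push, and the resulting dissipation is much larger than its cost. Since the monotonicity formula bounds the total dissipation, the total cost is small.

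There are two kinds of moves. \emph{Bubble moves} use the instability of all nonconstant harmonic maps $\R^3\to\Sp^n$ of linear energy growth. They force any concentration below the self-similar scale to dissipate persistently, and in three dimensions there is not enough energy for this. This yields a type I bound, up to a power of $\log|\log(T-t)|$, along a sequence of times. \emph{Shrinker moves} remove the remaining loss and exclude unstable shrinkers. Their cost must be covered for all centers $z$ simultaneously.

Finally, we show that $\eps$-stable shrinkers satisfy $E<2$, which is below the value of $E$ for a line of bubbles. This isolates the singular point and makes the type I bound persist. We use neither a comparison principle nor a \L ojasiewicz inequality.

\subsection{Notation and conventions}

Constants $C,c>0$ may depend on $n$ and $u_0$, except that constants in exponents do not. We write $Q_r(x,t)=B_r(x)\times[t-r^2,t]$, restricted to nonnegative times. For a ball $B$, the concentric ball of triple radius is $3B$. Norms on balls, such as $\|\cdot\|_{L^2(B_R)}$, are unweighted. By \emph{point selection} we mean the usual procedure of passing to a nearby point where a given length scale is less than half as large, until this is no longer possible.

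\section{Monotonicity and regularity}\label{Sec2}

Until the end of Section \ref{Sec5}, $H$ is only required to agree with a control on each compact subinterval of $[0,T)$. Define
\[
F_z(t)=\int|\nabla u|^2\omega_z\,dx,\qquad W_z=\partial_tu-\frac{(x-x_z)\cdot\nabla u}{2s},
\]
as well as the \emph{dissipation} $d\Dc_z=|W_z|^2\omega_z\,dx\,dt$ and the \emph{cost} $d\Cc_z=|H|^2\omega_z\,dx\,dt$. Struwe's computation \cite{St} gives $F_z'=-2\int W_z\cdot(W_z-P_uH)\omega_z$. Hence
\begin{equation}\label{Mono}
F_z(t_2)+\Dc_z([t_1,t_2])\le F_z(t_1)+\Cc_z([t_1,t_2]).
\end{equation}
If $\|H\|_*\le1$, then $F_z$ and the mass of $\Dc_z$ are at most $\Lambda:=1+\sup_zF_z(0)$. In particular, for all $x,t,r$,
\begin{equation}\label{Morrey}
\int_{B_r(x)}|\nabla u(t)|^2+\iint_{Q_r(x,t)}\big(|\partial_tu|^2+|H|^2\big)\le Cr .
\end{equation}

Let $r_u(x,t)=\sup\{r\le1:|\nabla u|\le1/r\text{ on }Q_r(x,t)\}$. We call a solution \emph{admissible} if
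\[
|H|\le r_u^{-2}\qquad\text{and}\qquad\|H\|_*^2\le c_* ,
\]
where $c_*=c_*(n)\le1$ is fixed in the next proof. The following lemma is a version of Struwe's $\eps$-regularity theorem.

\begin{lemma}\label{Ereg}
There are $\eps_0,\theta,r_0\in(0,1)$ and a compact set $\Kc\subset\R^3\times(0,\infty)$, depending only on $n$ and $u_0$, such that admissible solutions satisfy:
\begin{enumerate}
\item[(a)] If $r=r_u(x,t)\le r_0$, then $(x,t)\in\Kc$. Moreover, there is $z$ with $|x_z-x|+|t_z-t|^{1/2}\le Cr$ and $F_z(t')\ge c_*$ for $t'\le t-Cr^2$.
\item[(b)] If $r\le r_0$, $t+\theta r^2<T$ and $\int_{B_r(x)}|\nabla u(t)|^2\le\eps_0r$, then $r_u(x,t+\theta r^2)\ge r/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Point selection gives $(x_1,t_1)\in Q_{Cr}(x,t)$ such that $\varrho=r_u(x_1,t_1)\le r$ and $r_u\ge\varrho/2$ on $Q_{4\varrho}(x_1,t_1)$. There $|\nabla u|\le2/\varrho$ and $|H|\le4/\varrho^2$, so $\nabla u$ is uniformly H\"older continuous at scale $\varrho$. Also $|\nabla u|=1/\varrho$ at some point $(x_2,t_2)$ of $\overline{Q_\varrho(x_1,t_1)}$. Thus $F_z(t_2)\ge2c_*$ for $z=(x_2,t_2+\varrho^2)$, which defines $c_*$. By \eqref{Mono}, $F_z\ge c_*$ at all earlier times. The inequality $F_z(0)\ge c_*$ confines $z$ to a compact subset of $\R^3\times(0,\infty)$.

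(b) If $r_u(x,t+\theta r^2)\ll\sqrt\theta\,r$, then the center from (a) satisfies
\[
c_*\le F_z(t)\le C\theta^{-1/2}\eps_0+Ce^{-1/(10\theta)}
\]
by \eqref{Morrey}. This is false if first $\theta$ and then $\eps_0$ are chosen small.
\end{proof}

Hence, if $T<\infty$, there is a singular point $z_0=(x_0,T)\in\Kc$, and every singular point satisfies $F_{z_0}\ge c_*$ on $[0,T)$.

The \emph{static frame} and the \emph{similarity frame} with center $z$ and scale $\la$ are
\[
v(y,\tau)=u(x_z+\la y,\,t_z+\la^2\tau),\qquad v(y,\tau)=u(x_z+\la e^{-\tau/2}y,\,t_z-\la^2e^{-\tau}).
\]
They solve $\partial_\tau v=\Delta v-\frac\beta2y\cdot\nabla v+|\nabla v|^2v+P_vh$, with $(\beta,h)=(0,\la^2H)$ and $(1,sH)$, respectively. In the similarity frame $E(v)=F_z$, and dissipation and cost have the densities $\|\partial_\tau v\|^2$ and $\|h\|^2$ with respect to $d\tau$. We use frames only at length scales below $r_0$.

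\begin{lemma}\label{Slow}
Let $v$ be a frame of an admissible solution. Let $N$ be large, $100\le R\le N$ and $1\le M\le N$, and let $I=[\tau_-,\tau_+]$ have length at most $N$. Suppose that $\int_I\int_{B_R}|\partial_\tau v|^2\le\sigma^2$ with $\sigma\le N^{-C}$, and that at some time in $I$
\begin{equation}\label{Small}
\int_{B_{1/M}(y)}|\nabla v|^2\le\frac{\eps_0}{4M}\qquad\text{for all }y\in B_{R-1}.
\end{equation}
Then, with a constant $C_0$ depending only on $n$ and $u_0$, for $\tau,\tau'\in[\tau_-+1,\tau_+]$,
\[
|\nabla v(\tau)|\le C_0M\ \text{ on }B_{4R/5},\qquad\|v(\tau)-v(\tau')\|_{C^1(B_{4R/5})}\le N^C\sigma^{1/6}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff supported in $B_R$ with $|\nabla\chi|\le CN$. We have
\[
\frac d{d\tau}\int|\nabla v|^2\chi^2=-2\int\partial_\tau v\cdot\Big(\chi^2\big(\partial_\tau v+\tfrac\beta2y\cdot\nabla v-h\big)+2\chi\nabla\chi\cdot\nabla v\Big).
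\]
By \eqref{Morrey} and Cauchy--Schwarz,
\begin{equation}\label{LocEn}
\operatorname{osc}_I\int|\nabla v|^2\chi^2\le N^C\sigma .
\end{equation}
So Lemma \ref{Ereg}(b) applies to balls of radius $1/(2M)$ at all times in $I$. This gives the gradient bound, and parabolic estimates give $\|v(\tau)\|_{C^{1,1/2}}\le N^C$. Now interpolate with $\|v(\tau)-v(\tau')\|_{L^2(B_R)}\le\sqrt N\sigma$.
\end{proof}

A nonconstant harmonic map $\Sp^2\to\Sp^n$ has $\int|\nabla w|^2\ge8\pi$, so a line of bubbles has $F\ge2$. Below this value, singular points are isolated.

\begin{lemma}\label{Iso}
There is $c_1>0$ with the following property. Let $u$ be admissible, $z_0=(x_0,T)$, $r\le r_0$ and $r^2<T$. Assume that $(\Dc_{z_0}+\Cc_{z_0})([T-r^2,T))\le c_1$, and that $F_z(t)\le1.99$ for $t\ge T-r^2$ whenever $|x_z-x_0|\le2r$ and $t_z\le T+r^2$. Then
\[
|\nabla u(x,t)|\le(c_1r)^{-1}\qquad\text{for }|x-x_0|=r,\quad T-c_1r^2\le t<T .
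\]
\end{lemma}

The proof is given in Appendix \ref{App}. It uses the initial data only through $\Lambda$, so it also applies to the self-similar flow of a shrinker with bounded $F_z$.

\section{Spectral properties of shrinkers}

\subsection{Identities}

Write $e=|\nabla U|^2$, $E=E(U)$ and $E_i=\|X_i\|^2$ for $i=1,2,3$. For a vector field $Z$ on $\R^3$, integration by parts gives
\[
(\Rc(U),Z\cdot\nabla U)=\big\langle\tfrac12e\,(\operatorname{div}Z-\tfrac12y\cdot Z)-\textstyle\sum_{k,l=1}^3\partial_kZ_l\,X_k\cdot X_l\big\rangle .
\]
We insert $Z=\partial_i$, $y_i\partial_i$, $y_iy-|y|^2\partial_i$, $y/|y|$ and $|y|^2y$, and obtain
\begin{equation}\label{Poh}
\begin{gathered}
\av{ey_i}\doteq0,\qquad\av{ey_i^2}\doteq2E-4E_i,\qquad(X_0,X_i)\doteq0,\\
4\av{|X_0|^2|y|^{-3}}\doteq\av{e|y|},\qquad8\|X_0\|^2\doteq\av{e(6|y|^2-|y|^4)} .
\end{gathered}
\end{equation}
Here $\doteq$ means equality for shrinkers, and equality up to $O(\|\Rc(U)\|)$ for time slices of a similarity frame. In particular,
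\begin{equation}\label{Axis}
\av{e(y_1^2+y_2^2)}\doteq4E_3 .
\end{equation}
It follows that $X_0,\dots,X_3$ are linearly independent on every shrinker. Differentiating $\Rc=\Rc(U)$ gives, for every smooth $U$,
\begin{equation}\label{Comm}
(J+\tfrac12)X_i=-P_U\partial_i\Rc,\qquad(J+1)X_0=-P_U(y\cdot\nabla\Rc)-2\Rc .
\end{equation}

\begin{lemma}\label{Gen}
Let $U$ be a time slice of a similarity frame of an admissible solution, with $E\ge c_*$. Suppose that $|\nabla U|\le M$ on $B_Y$, where $M$ is large, $e^{Y^2}\ge M^{100}$ and $\|\Rc(U)\|\le M^{-4}$. Then $\|\sum\xi_jX_j\|_{L^2(B_Y)}\ge M^{-2}|\xi|$ for all $\xi\in\R^4$.
\end{lemma}

\begin{proof}
By \eqref{Morrey}, the set $|y|>Y$ contributes $O(M^{-10})$ to all integrals below. Let $\varrho=c/M$ with $c$ small. The tube of radius $\varrho$ about any axis carries at most half of $E$. So \eqref{Axis} gives $\|\partial_\nu U\|^2\gtrsim M^{-2}$ for all unit vectors $\nu$.

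Next, $\av{e|y|}\gtrsim1$ by \eqref{Morrey}, while $B_\varrho$ contributes at most $Cc^2$ to $\av{|X_0|^2|y|^{-3}}$. Hence $\|X_0\|^2\gtrsim M^{-3}$. Finally, $(X_0,X_i)=O(M^{-4})$.
\end{proof}

On a shrinker, $J=\nabla^*\nabla+\mathcal V$ on $U^*T\Sp^n$, with $\mathcal V\ge-q$ and $q=C(1+|y|^2)$. By \cite[Theorem 2.7]{BMS}, an operator $\nabla^*\nabla+\mathcal V$ with smooth $\mathcal V\ge-q$ is essentially self-adjoint on $C_c^\infty$, for any smooth positive measure, if $q\ge1$, $q^{-1/2}$ is Lipschitz, and $q^{-1}$ times the metric is complete. These conditions hold here, and $J$ denotes the closure.

\subsection{Instability of bubbles}

The next lemma is in essence due to Schoen--Uhlenbeck \cite{SU} and Lin--Wang \cite{LW}. We recall the argument. If $a$ runs through an orthonormal basis of $\R^{n+1}$ and $w$ is a map into $\Sp^n$, then the fields $V_a=\varphi P_wa$ satisfy
\begin{equation}\label{Trace}
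\sum_a\big(|\nabla V_a|^2-|\nabla w|^2|V_a|^2\big)=n|\nabla\varphi|^2-(n-2)|\nabla w|^2\varphi^2 .
\end{equation}

\begin{lemma}\label{Liou}
Let $w:\R^3\to\Sp^n$, $n\ge3$, be smooth, harmonic and nonconstant, with $\int_{B_r}|\nabla w|^2\le Cr$ for all $r$. Then $\int|\nabla V|^2-|\nabla w|^2|V|^2<0$ for some compactly supported tangent field $V$.
\end{lemma}

\begin{proof}
Otherwise \eqref{Trace} gives $\frac13\int e\varphi^2\le\int|\nabla\varphi|^2$, where $e=|\nabla w|^2$. Let $\Pi$ be the trace-free part of $(\partial_kw\cdot\partial_lw)$. Bochner's formula reads $\frac12\Delta e=|\nabla dw|^2-\frac23e^2+|\Pi|^2$. Since $\nabla dw$ is symmetric and trace-free, $|\nabla\sqrt e|^2\le\frac23|\nabla dw|^2$. Therefore $g=(e+\varsigma)^{1/4}$, with $\varsigma>0$, satisfies
\[
g\Delta g+\tfrac13eg^2\ge\tfrac12|\Pi|^2g^{-2}.
\]
Taking $\varphi=g\chi$, we get $\frac12\int|\Pi|^2g^{-2}\chi^2\le\int g^2|\nabla\chi|^2$. Let $\varsigma\to0$. Since $\int_{B_r}\sqrt e\le Cr^2$, logarithmic cutoffs give $\Pi=0$. The stress-energy tensor is divergence free, so $e$ is constant. The growth bound gives $e=0$, a contradiction.
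\end{proof}

\subsection{Stable shrinkers}

The fields $P_Ua$ were used in \cite{BKS} to prove, in our normalization, that stable shrinkers have $E\le\frac{3n}{2(n-2)}$. We need a bound below $2$.

\begin{proposition}\label{Stable}
Let $n\ge3$, $\eps\le\frac1{100}$, and let $U$ be an $\eps$-stable shrinker. Then $E\le1.97$, $|\nabla U|\le M_0$ and $|\nabla U|\le C/(1+|y|)$, with constants depending only on $n$. Moreover, $n\le4$.
\end{proposition}

\begin{proof}
Rotate the axes so that $X_0,\dots,X_3$ are orthogonal. Stability gives
\[
(JV,V)\ge-\eps\|V\|^2-\sum_j\mu_j(V,X_j)^2/\|X_j\|^2 .
\]
Summing over $V=V_a$ and using \eqref{Trace}, we obtain for bounded Lipschitz $\varphi$
\begin{equation}\label{Stab}
(n-2)\av{e\varphi^2}\le n\av{|\nabla\varphi|^2}+\Big(\eps n+\sum_j\mu_jq_j\Big)\av{\varphi^2},
\qquad q_j=\frac{|\av{\varphi X_j}|^2}{\av{\varphi^2}\|X_j\|^2}\le1 .
\end{equation}

\emph{The bound on $E$.} Take $\varphi=1$. We have $\av{X_i}=\frac12\av{y_iU}$. Bessel's inequality on each sphere $|y|=r$ and Minkowski's inequality in $r$ give
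\[
\sum_{i=1}^3|\av{X_i}|^2\le\frac1{12}\av{|y|}^2=\frac4{3\pi}.
\]
By \eqref{Poh}, $E_i\le E/2$, so two of the $E_i$ are at least $E/4$. Thus $q_1+q_2+q_3\le1+\frac{16}{3\pi E}$. Now \eqref{Stab} yields $E\le\frac32+3\eps+\frac8{3\pi E}$, and so $E\le1.97$.

\emph{The gradient bounds.} For the flow $U(x/\sqrt{-t})$, every $F_z$ is nonincreasing and tends to $E$ as $t\to-\infty$. So $F_z\le1.97$, and Lemma \ref{Iso} gives $|\nabla U|\le C/|y|$ outside a fixed ball. Suppose that the gradients of a sequence of such shrinkers were unbounded inside this ball. Rescaling at the maximum would give a map $w$ as in Lemma \ref{Liou}. Transplanting its unstable field, we would get $\inf\operatorname{spec}J\to-\infty$. But $J\ge-1$.

\emph{The bound on $n$.} Take $\varphi=|\nabla U|$, and put
\[
A=\av{e^2}/E,\quad B=\av{|\nabla dU|^2}/E,\quad G=\av{|\nabla\varphi|^2}/E,\quad S=\|X_0\|^2/(4E).
\]
By \eqref{Poh}, $\av{e|y|^2}=2E$. Hence $\av{e|y|^4}\ge4E$ and $S\le\frac14$. Also $\av{\varphi\,y\cdot\nabla\varphi}=-E$, so $G\ge\frac12$ by Cauchy--Schwarz.

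The identity $\sum_i(JX_i,X_i)=-E/2$ and the inequality $|\nabla^2U|^2\ge|\nabla dU|^2+\frac13e^2$ give $A\ge\frac32(B+\frac12)$. The trace of $\nabla dU$ is $X_0/2$. If $\Phi$ is its trace-free part, then $|\nabla\varphi|\le\sqrt{2/3}\,|\Phi|+\frac13|X_0/2|$. By Cauchy--Schwarz, $B+\frac23S\ge\frac97G$. Also $B\ge G$.

Write $X_i=\varphi b_i+X_i'$ with $b_i\in\R^{n+1}$ and $\av{\varphi X_i'}=0$, so that $\|X_i'\|^2=E_i(1-q_i)$. Since $\av{ey_i}=0$, we have $\av{\varphi X_0}=\sum_i\av{\varphi y_iX_i'}$. Therefore
\[
4SE^2q_0=|\av{\varphi X_0}|^2\le\sum_{i=1}^3(2E-4E_i)E_i\cdot\sum_{i=1}^3(1-q_i)\le\frac23E^2\sum_{i=1}^3(1-q_i).
\]
It follows that $\sum_j\mu_jq_j\le\frac32+q_0(1-3S)\le\frac52-3S$. For $n\ge5$, \eqref{Stab} now gives
\begin{align*}
\eps n&\ge\tfrac{3n-16}4+\tfrac32(n-5)B+\tfrac92\big(B+\tfrac23S\big)-nG\\
&\ge\tfrac{3n-16}4+\big(\tfrac{n-5}2+\tfrac{11}{14}\big)G\ \ge\ n-5+\tfrac17 ,
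\end{align*}
which is impossible.
\end{proof}

\section{Construction of the control}\label{Sec4}

\subsection{Setup}

We may assume $\eps^2\le c_*$. The parameters are chosen in the following order:
\begin{itemize}
\item large absolute exponents $a$ and $b$, and then $p$;
\item a small $\kappa>0$, and then $\ell\ge4/\eps$ with $e^{-\eps\ell/2}\le\kappa\sqrt\eps$;
\item a large $K_0\ge e^\ell$, and finally a small $\la_0$.
\end{itemize}
For $\la\le\la_0$ put
\[
j(\la)=\log(1/\la),\qquad L(\la)=(\log j(\la))^2 .
\]
We may assume $L\ge K_0$. Unless stated otherwise, the exponent in $K^C$ is independent of $b$, while the exponent in $L^C$ may depend on $a,b,p$.

For each dyadic $\la\le\la_0$ fix a finite $\la^{10}$-dense subset of $\Kc$. Each point $z$ of it gives two \emph{candidates} of scale $\la$. For the \emph{bubble candidate}, $v$ is the static frame, and for the \emph{shrinker candidate} it is the similarity frame. A candidate \emph{starts} at $\tau=0$.

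A shrinker candidate is \emph{mild} if $|\nabla v(y,-1)|\le3M_0$ for $|y|\le\la^{-1/2}$. We put $K=K_0$ if it is mild and $K=L(\la)^{200p}$ otherwise, and $\delta=K^{-b}$. The remaining parameters are:
\[
\begin{array}{l|cccc}
 & R & M & \sigma & \tau_{\max}\\\hline
\text{bubble} & L^5 & C_0 & L^{-a} & L\\
\text{shrinker} & \sqrt{\log K} & K & \delta^{1/2} & \ell
\end{array}
\]
We monitor the quantity $m(\tau)=\int_{-2}^\tau\int_{B_{4R}}|\partial_\tau v|^2$.

\begin{definition}\label{Ready}
Let $U=v(\cdot,0)$. A candidate is \emph{ready} if $|\nabla U|\le M$ on $B_{4R}$, $\sup_{B_R}|\nabla U|\ge2/R$, and the following holds. For a bubble candidate, $m(0)\le\sigma^2/2$ and $\int_{B_6}|\nabla U|^2\ge\eps_0/4$. For a shrinker candidate, $m(0)\le\delta^4$ and:
\begin{enumerate}
\item[(S1)] $\|U\|_{C^3(B_R)}\le K$, and $\|\sum\xi_jX_j\|_{L^2(B_R)}\ge|\xi|/K$ for all $\xi\in\R^4$.
\item[(S2)] There are $\mu\in[\eps,K]$ and a tangent field $V\in C_c^\infty(B_{R/2})$ with $\|V\|=1$, $\|V\|_{C^2}\le K$ and
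\[
\|JV+\mu V\|\le\kappa\mu,\qquad|(\Rc(U),V)|+\sum_j|(JV,X_j)|\le\delta^2 .
\]
\end{enumerate}
\end{definition}

Candidates are examined at their starting times, in chronological order, with ties broken arbitrarily. A ready candidate becomes a \emph{move} unless the image of $B_R\times[-1,0]$ in space-time meets the region of an earlier move of the same kind. A move ends at the first time $\tau_{\rm end}$ at which $m=\sigma^2$ or $\tau=\tau_{\max}$, or at time $T$. Its \emph{region} is the image of $B_R\times[-1,\tau_{\rm end}]$. Regions of moves of the same kind are thus disjoint.

Each move contributes a control supported in its region and in $\tau\ge0$, and $H$ is the sum of these. For a shrinker move the contribution is, in its frame,
\begin{equation}\label{Push}
h=\delta\sqrt\mu\,V\qquad\text{for }0<\tau<1/\mu .
\end{equation}
For bubble moves it is given by Lemma \ref{Bub}. While $\nabla u$ is bounded, only finitely many candidates can be ready. So the rule defines $u$ and $H$ up to the maximal time $T$, and we set $H=0$ afterwards.

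The following statements are proved on any time interval on which $u$ is admissible. Proposition \ref{Size} closes this bootstrap.

By Lemma \ref{Slow}, $|\nabla v|\le CM$ on $B_{3R}\times[-1,\tau_{\rm end}]$. For $a$ and $b$ large we also have there
\begin{equation}\label{Close}
\|v(\tau)-U\|_{C^1(B_{3R})}\le
\begin{cases}L^{-2}&\text{for bubble moves,}\\K^C\delta^{1/12}&\text{for shrinker moves.}\end{cases}
\end{equation}
Hence each time slice of a region is a ball $B$, of radius $\varrho$ say, with
\begin{equation}\label{Ball}
\sup_B|\nabla u|\ge1/\varrho,\qquad\sup_{3B}|\nabla u|\le\Gamma/\varrho,
\end{equation}
where $\Gamma=CMR$. The same holds for ready candidates when $\tau\in[-1,0]$.

Suppose that two balls satisfying \eqref{Ball} at the same time intersect, and that $\varrho_1\le\varrho_2$. Then $B_1\subset3B_2$, and so
\begin{equation}\label{Compare}
\varrho_1\le\varrho_2\le\Gamma_2\varrho_1 .
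\end{equation}
In particular, the scales of two moves whose regions meet differ at most by a factor $L^C$. If both are bubble moves, this exponent is absolute.

\subsection{Bubble moves}

Let $\eta=j(\la)^{-2}=e^{-2\sqrt L}$.

\begin{lemma}\label{Bub}
At the start of a bubble move one can choose its control $h$, supported in $0<\tau<1$ and with $\|h\|_{C^k_y}\le C_k\eta$ for all $k$, such that the following holds. If the region of the move meets the region of no shrinker move, then the move ends before $\tau=L$.
\end{lemma}

\begin{proof}
If an earlier shrinker move meets $B_R\times[-1,0]$, take $h=0$. Otherwise no control acts there, so all derivatives of $U$ are bounded on $B_{R-1}$. As $\la\to0$, such maps subconverge to harmonic maps in a compact family to which Lemma \ref{Liou} applies. Let $A=-P_U\Delta-|\nabla U|^2$. In this proof, products and norms are unweighted. By compactness there is a tangent field $V$ with $\|V\|=1$ and $(AV,V)\le-\nu<0$, where $\nu$, the support of $V$ and its $C^k$ norms are controlled independently of $\la$.

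Suppose that $v^0$ and $v^1$ are any two solutions on $B_R\times[0,L]$ with initial value $U$ and controls
\[
h^0=0,\qquad h^1=\eta(V+\tau AV)\mathbf 1_{\tau<1},
\]
and that both stay within $L^{-2}$ of $U$ in $C^1(B_R)$. We will derive a contradiction. It follows that one of $h^0,h^1$ admits no such solution. We choose that one, and \eqref{Close} gives the lemma.

The difference $w=v^1-v^0$ solves
\[
\partial_\tau w=\Delta w+|\nabla v^0|^2w+\big(\nabla(v^0+v^1)\cdot\nabla w\big)v^1+P_{v^1}h^1 .
\]
We have $P_Uv^1=O(L^{-2})$ and $U\cdot w=(U-\frac12(v^0+v^1))\cdot w$. Therefore
\[
(\partial_\tau+A)P_Uw=h^1+O(L^{-2})\big(|h^1|+|P_Uw|+|\nabla P_Uw|\big).
\]
Choose $\chi\in C_c^\infty(B_{R/2})$ with $\chi=1$ on $\operatorname{supp}V$ and $|\nabla\chi|+|\nabla^2\chi|\le CL^{-2}\chi+Ce^{-L^2}$. Such a function is obtained by cutting off a weight which decays like $e^{-|y|/L^2}$. Then $\psi=\chi P_Uw$ satisfies
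\[
\partial_\tau\psi+A\psi=h^1+g,\qquad\|g\|\le CL^{-2}\big(\|\psi\|_{H^1}+\eta\big).
\]
Since $(\partial_\tau+A)(\eta\tau V)=h^1$ for $\tau<1$, the energy estimate gives $\psi(1)=\eta(V+O(L^{-2}))$ in $H^1$.

For $\tau\ge1$ we use logarithmic convexity, as in \cite{AN}. The quotient $\mathcal N=(A\psi,\psi)/\|\psi\|^2$ satisfies
\[
\mathcal N'=\frac{2\big((A-\mathcal N)\psi,\;g-(A-\mathcal N)\psi\big)}{\|\psi\|^2}\le\frac{\|g\|^2}{2\|\psi\|^2}.
\]
As long as $\mathcal N\le-\nu/2$ and $\|\psi\|\ge\eta/2$, we have $\|\psi\|_{H^1}\le C\|\psi\|$. Hence $\mathcal N'\le CL^{-4}$ and $(\log\|\psi\|)'\ge\nu/4$. So both conditions persist up to $\tau=L$, and $\|\psi(L)\|\ge c\eta e^{\nu L/4}$. This contradicts $\|\psi\|\le CR^{3/2}$.
\end{proof}

\subsection{Shrinker moves}

Normalize a shrinker move so that its center is $(0,0)$ and its scale is $1$. It then starts at $t=-1$. In these units, call a center $z$ \emph{near} if $|z|:=|x_z|+|t_z|<\delta^{3/4}$, and \emph{far} otherwise. Let $c_z$ be the cost of \eqref{Push} with respect to $z$. Let $\Omega$ be the part of the region where $-1\le\tau\le-\frac12$.

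\begin{lemma}\label{Pay}
\begin{enumerate}
\item[(a)] If $z$ is far and $t_z\ge-1$, then $\iint_\Omega|W_z|^2\ge K^{-3}\delta^{3/2}$ and $c_z\le\delta^{1/4}\Dc_z(\Omega)$.
\item[(b)] If $z$ is near, then $c_z\le2\delta^2$. If the move ends before $T$, then the times with $-2\le\tau\le\tau_{\rm end}$ carry $\Dc_z$-mass at least $\delta^2/(64\kappa^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{Shift}
W_z=W_{(0,0)}+\frac1{2s}\Big(\frac{t_z}{|t|}x+x_z\Big)\cdot\nabla u .
\end{equation}

(a) By (S1), \eqref{Close} and $m(0)\le\delta^4$, the $L^2(\Omega)$ norm of $W_z$ is at least $cK^{-1}|z|/(1+|z|)-C\delta^2$. This gives the first claim.

Let $(x_1,t_1)\in\Omega$, let $(x,t)$ lie in the support of the control with $t<t_z$, and put $s_1=t_z-t_1$. Then $\frac12\le s_1-s\le3$ and
\[
\frac{|x_1-x_z|^2}{s_1}\le\frac{|x-x_z|^2}{s}+\frac{|x-x_1|^2}{s_1-s}\le\frac{|x-x_z|^2}s+C\log K .
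\]
Since $s^{-1/2}$ is integrable, we get $c_z\le K^C\delta^2\inf_\Omega\omega_z$. The second claim follows for $b$ large.

(b) On the monitored set we have $\frac12\le\omega_z/\omega_{(0,0)}\le2$. Hence $c_z\le2\delta^2$. If the move ends because $m=\delta$, then the last term in \eqref{Shift} has norm at most $K^C\delta^{3/4}$ by \eqref{Morrey}. So the dissipation is at least $K^{-C}\delta$, which suffices.

Suppose now that $\tau_{\rm end}=\ell$. Let $\tilde v$ be the similarity frame with center $z$ in which $t=-1$ corresponds to $\tau=0$, and let $\tilde h$ be the total control in this frame. Put
\[
\alpha(\tau)=(\Rc(\tilde v(\tau)),V),\qquad N^2=\int_0^{\ell-1}\|\partial_\tau\tilde v\|^2d\tau .
\]
Assume for contradiction that $N\le\delta/(8\kappa)$.

As a function of $z$, $\alpha(0)$ has the value $(\Rc(U),V)$ at $z=0$, and its first derivatives there are constant multiples of $(JV,X_j)$. Its second derivatives are $O(K^C)$. So (S2) gives $|\alpha(0)|\le K^C\delta^{3/2}$.

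Differentiating and integrating by parts, we find
\[
\alpha'=\big(\partial_\tau\tilde v,\ \Delta_\gamma V+|\nabla\tilde v|^2V\big)-2\big(\partial_\tau\tilde v,\ (\tilde v\cdot V)\Delta_\gamma\tilde v+\nabla(\tilde v\cdot V)\cdot\nabla\tilde v\big).
\]
On $\operatorname{supp}V$, both $\tilde v-U$ and $\tilde v\cdot V$ are $O(K^C\delta^{1/12})$ in $C^1$. Moreover, $\partial_\tau\tilde v=\Rc(\tilde v)+P_{\tilde v}\tilde h$ is tangent along $\tilde v$. Hence (S2) gives
\[
\big|\alpha'-\mu\alpha-\mu(P_{\tilde v}\tilde h,V)\big|\le\|\partial_\tau\tilde v\|\big(2\kappa\mu+\|\partial_\tau\tilde v\|+\|\tilde h\mathbf 1_{\operatorname{supp}V}\|\big).
\]
By \eqref{Compare}, bubble moves contribute at most $L^Cj^{-2}\le\delta^2$ to $|\tilde h|$ on $\operatorname{supp}V$. So \eqref{Push} yields
\[
\int_0^{\tau_1}\mu e^{-\mu\tau}(P_{\tilde v}\tilde h,V)\,d\tau\ge\tfrac12\delta\sqrt\mu\qquad\text{for }\tau_1\in[\ell/2,\ell-1].
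\]
We can choose $\tau_1$ so that $|\alpha(\tau_1)|\le N+\delta^2$, and we have $e^{-\mu\tau_1}\le\kappa\sqrt\mu$. Integrating $(e^{-\mu\tau}\alpha)'$ over $[0,\tau_1]$, we obtain
\[
\tfrac12\delta\sqrt\mu\le3\kappa\sqrt\mu\,N+K^C\delta^{3/2}\le\tfrac38\delta\sqrt\mu+K^C\delta^{3/2}.
\]
This is a contradiction.
\end{proof}

Consequently, a shrinker move produces dissipation for every singular point nearby.

\begin{lemma}\label{Mark}
Let $z_0=(x_0,T)$. Suppose that the region of a shrinker move of scale $\la$ contains a point $(x,t)$ with $|x-x_0|\le Yr$ and $r^2\le T-t\le e^5r^2$. Then there is a time interval $I\ni t$, of length at most $C\la^2$ and at distance at least $ce^{-\ell}r^2$ from $T$, with
\[
\Dc_{z_0}(I)\ge e^{-CY^2}K^{-Cb}\min(1,\la/r).
\]
\end{lemma}

\begin{proof}
If $z_0$ is near, then $\la\gtrsim r$ and the move ends before $T$, so Lemma \ref{Pay}(b) applies. If $z_0$ is far, we use Lemma \ref{Pay}(a). Since the move starts before $T$, the points $(x',t')\in\Omega$ satisfy $T-t'\simeq\max(r,\la)^2$ and $|x'-x_0|\le Yr+4R\la$. This bounds $\omega_{z_0}$ from below on $\Omega$.
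\end{proof}

Next we show that unstable shrinkers give rise to ready candidates.

\begin{lemma}\label{Field}
Let $U$ be a shrinker which is not $\eps$-stable.
\begin{enumerate}
\item[(a)] There are $\mu\ge\eps$ and a ball $B$ such that every smooth map $U'$ sufficiently close to $U$ in $C^5(B)$ has a tangent field $V\in C_c^\infty(B)$ with
\[
\|V\|=1,\quad\|V\|_{C^2}\le C_U,\quad\|JV+\mu V\|\le\kappa\mu,\quad|(JV,X_j)|\le C_U\|\Rc(U')\|_{C^1(B)} .
\]
Here $J$ and $X_j$ refer to $U'$.
\item[(b)] There is a lower bound for $K_0$, independent of $U$, above which the following holds. If $|\nabla U|\le3M_0$, $E(U)\ge c_*$ and $U_k\to U$ in $C^5(B_R)$, where $R=\sqrt{\log K_0}$, then $U_k$ satisfies \textup{(S1)} and \textup{(S2)} with $K=K_0$ for large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We only use that $J$ has a spectral point $-\mu\le-\eps$ on $\{X_0,\dots,X_3\}^\perp$. Since $C_c^\infty$ is a core and the $X_j$ are independent, there is a compactly supported unit field, orthogonal to all $X_j$, with $\|JV+\mu V\|\le\kappa\mu/2$. Apply $P_{U'}$, restore orthogonality by a small correction in a fixed ball, and normalize. The last bound then follows from \eqref{Comm}.

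(b) For shrinkers with $|\nabla U|\le3M_0$, the operator $J$ has compact resolvent, and its eigenvalues are continuous under $C^\infty_{\rm loc}$ convergence. So those which also have $E\ge c_*$ and a spectral point as in (a) form a compact set. Cover it by finitely many neighborhoods as in (a). Condition (S1) holds uniformly on this set if $K_0$ is large.
\end{proof}

\subsection{The size of the control}

\begin{proposition}\label{Size}
The solution defined by the rule is admissible on $[0,T)$, and $\|H\|_*\le\eps$.
\end{proposition}

\begin{proof}
Assume admissibility up to a time $t<T$. We improve both bounds up to $t$. The claim then follows by continuity.

In a ball satisfying \eqref{Ball} we have $r_u\le2\varrho$. The control of the corresponding move is much smaller than $\varrho^{-2}$, and at most two moves act at any point. So $|H|\le\frac12r_u^{-2}$.

\emph{Shrinker moves.} Fix $z$. The sets $\Omega$ are disjoint. So by Lemma \ref{Pay}(a), the moves for which $z$ is far cost at most $K_0^{-b/4}\Lambda$ in total.

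If $z$ is near for a move, then every time slice of its region contains $x_z$. These moves therefore occupy disjoint time intervals, and at most one of them is running at time $t$. The slightly longer intervals in Lemma \ref{Pay}(b) overlap at most three times. So these moves cost at most $400\kappa^2\Lambda+2K_0^{-2b}$. For $\kappa$ small and $K_0$ large, the shrinker moves together have norm at most $\eps/4$.

\emph{Bubble moves.} Fix $\la$. By Lemma \ref{Bub}, a move of scale $\la$ which has ended either has $m=\sigma^2$, or has met a shrinker move. A shrinker move of scale $\la'$ satisfies $\iint_\Omega|\partial_tu|^2\ge cK^{-2}\la'$ by (S1). In both cases, by \eqref{Compare}, $\iint|\partial_tu|^2\ge L^{-C}\la$ on a cylinder of size $L^C\la$ about the center of the bubble move. These cylinders overlap at most $L^C$ times, since the regions are disjoint.

The moves still running at time $t$ occupy disjoint balls, each with energy at least $c\la$. Thus, by \eqref{Morrey}, at most $L^Cr/\la$ moves of scale $\la$ meet a given $Q_r$ with $r\ge\la$. Since $\Kc$ is compact, there are at most $L^C/\la$ in total. Their joint control $H_\la$ therefore satisfies
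\[
\iint_{Q_r}|H_\la|^2\le L^C\eta^2\min(r^5\la^{-4},\,r,\,1)\qquad\text{for all }r>0 .
\]
Decomposing $\omega_z$ dyadically in $s$, we obtain $\|H_\la\|_*^2\le L^C\eta^2j=L^Cj^{-3}$. The $H_\la$ have disjoint supports, and the sum over dyadic $\la\le\la_0$ is at most $\eps^2/16$ if $\la_0$ is small. Altogether, $\|H\|_*\le\eps/2$ up to time $t$.
\end{proof}

\section{Analysis of a singular point}\label{Sec5}

Let $u$ be the solution defined by the rule. Assume that $T<\infty$, and let $z_0=(x_0,T)$ be a singular point. From now on $U(y,\tau)$ denotes the similarity frame with center $z_0$ and scale $1$.

The measure $\Dc_{z_0}+\Cc_{z_0}$ is finite. By the pigeonhole principle there are $\tau_k\to\infty$ with
\begin{equation}\label{Good}
(\Dc_{z_0}+\Cc_{z_0})\big(\{|\tau-\tau_k|\le\tau_k^{1/4}\}\big)\le\tau_k^{-1/2}.
\end{equation}
Put $r=e^{-\tau_k/2}$, $L=L(r)$ and $Y=(200p\log L)^{1/2}$. Note that $L^C\tau_k^{-c}\to0$ for all $C,c>0$.

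\subsection{An almost type I bound}

\begin{lemma}\label{Almost}
For large $k$ we have $|\nabla U|\le C_0L^p$ on $B_{5Y}\times[\tau_k-L,\tau_k]$. On this set, $U$ and $\nabla U$ vary in time by at most $\tau_k^{-c}$.
\end{lemma}

\begin{proof}
By \eqref{Good} and Lemma \ref{Slow}, it suffices to find one time in $[\tau_k-1,\tau_k]$ at which \eqref{Small} holds with $M=L^p$ and $R=7Y$. Suppose there is none, and fix any $t$ in the corresponding time interval.

Let $\varrho(x)$ be the least radius with $\int_{B_\varrho(x)}|\nabla u(t)|^2=\eps_0\varrho/4$. By assumption and point selection, there is $x\in B_{13Yr}(x_0)$ such that $\varrho(x)\le2rL^{-p}$, and $\varrho(\cdot)\ge\varrho(x)/2$ within distance $L(\varrho(x))^6\varrho(x)$ of $x$. Take the dyadic $\la\in(\varrho(x)/4,\varrho(x)/2]$ and write $L'=L(\la)$.

Consider the bubble candidate of scale $\la$ nearest to $(x,t+3\la^2)$. This point lies in $\Kc$, which we may take to contain a neighborhood of all possible singular points. If
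\[
\int_t^{t+4\la^2}\!\!\int_{B_{6R\la}(x)}|\partial_tu|^2\le\sigma^2\la/2,
\]
then the candidate is ready, by Lemma \ref{Slow} with $M=1$ and by \eqref{LocEn}. It then becomes a move, or it meets an earlier bubble move. By Lemma \ref{Bub} and \eqref{Compare}, there is in every case a cylinder $Q$ of size $L'^{C_1}\la$ centered at $(x,t)$, with $C_1$ depending only on $a$, such that one of the following holds:
\begin{enumerate}
\item[(A)] $\iint_Q|\partial_tu|^2\ge L'^{-C_1}\la$;
\item[(B)] $Q$ meets the region of a shrinker move whose scale is within a factor $L'^C$ of $\la$.
\end{enumerate}
We fix $p=2C_1+2$. Since $\la L(\la)^C$ is increasing for small $\la$, the cylinder $Q$ is much smaller than $r$.

On $Q$ we have $|W_{z_0}-\partial_tu|\le CYr^{-1}|\nabla u|$. By \eqref{Morrey}, the square integral of this difference is at most $CY^2r^{-2}(L'^{C_1}\la)^3\ll L'^{-C_1}\la$. Also $\omega_{z_0}\ge L^{-C}/r$ on $Q$. We use these facts in case (A), and Lemma \ref{Mark} in case (B). Either way we obtain an interval $I_t\ni t$ inside the window of \eqref{Good}, with $|I_t|\le L'^C\la^2$ and
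\[
\Dc_{z_0}(I_t)\ge L'^{-C}\,\frac\la r\ge L^{-2C}\,\frac{|I_t|}{r^2}.
\]
The intervals $I_t$ cover an interval of length at least $r^2$. By Vitali's covering lemma, the window has dissipation at least $L^{-C}$. This contradicts \eqref{Good}.
\end{proof}

\subsection{One stable blowup limit}

\begin{lemma}\label{One}
A subsequence of $U(\cdot,\tau_k)$ converges in $C^1_{\rm loc}$ to an $\eps$-stable shrinker.
\end{lemma}

\begin{proof}
Let $\mathcal Z=B_{3Y/2}\times[\tau_k-5,\tau_k]$. By Lemma \ref{Almost} and $F_{z_0}\ge c_*$, its time slices satisfy \eqref{Ball} with $\Gamma\le L^C$. So every move that meets $\mathcal Z$ has scale within a factor $L^C$ of $r$. By Lemma \ref{Mark} and \eqref{Good}, \emph{no shrinker move meets $\mathcal Z$}.

Bubble moves contribute at most $\tau_k^{-1}$ to each spatial $C^m$ norm of $h$ on $\mathcal Z$, for large $k$. Parabolic estimates give $|\nabla^mU|\le C_mL^{mp}$ on $B_{5Y/4}\times[\tau_k-4,\tau_k]$. By \eqref{Good} and interpolation, on this set
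\begin{equation}\label{Res}
|\nabla^m\Rc(U)|\le\tau_k^{-c}\qquad\text{for }m\le10 .
\end{equation}

Choose a dyadic $\la$ with $-2\log\la\in[\tau_k-3,\tau_k-1]$, and take the shrinker candidate of scale $\la$ nearest to $z_0$. Its frame differs from that of $z_0$ by a time shift and an error $O(\la^7)$, which is negligible. Let $U_k=v(\cdot,0)$. This candidate cannot be ready, for otherwise it would become a move that meets $\mathcal Z$.

By \eqref{Good}, it satisfies $m(0)\le\delta^4$. It also satisfies the two gradient conditions in Definition \ref{Ready}. If it is not mild, then it satisfies (S1) as well. To see this, apply Lemma \ref{Gen} on $B_{0.9Y}$ at a nearby time where $\|\Rc(U)\|\le2\tau_k^{-1/4}$, and use Lemma \ref{Almost}. We pass to a subsequence and distinguish two cases.

\emph{Case 1: $M_k:=|\nabla U_k(y_k)|$ satisfies $M_k/(1+|y_k|)\to\infty$ for some $y_k\in B_{Y/4}$.} Then the candidate is not mild. After point selection, the maps $U_k(y_k+\cdot/M_k)$ converge in $C^{10}_{\rm loc}$ to a nonconstant harmonic map $w$ with bounded derivatives and linear energy growth. By Lemma \ref{Liou}, the operator $A=-P_w\Delta-|\nabla w|^2$ on unweighted $L^2$ has a spectral point $-\nu<0$. Hence there is a compactly supported tangent field $Z$ with
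\[
\|(A+\nu)A^2Z\|_{L^2}<\tfrac12\kappa\nu\|A^2Z\|_{L^2}.
\]
Let $Z_k=P_{U_k}Z(M_k(\cdot-y_k))$, and let $V$ be the normalization of $(J+1)(J+\frac12)Z_k$. Put $\mu=\nu M_k^2$.

The Gaussian weight is asymptotically constant on $\operatorname{supp}Z_k$, and the rescaled operators $M_k^{-2}J$ converge to $A$. So $\|JV+\mu V\|\le\kappa\mu$. Also $\mu\in[\eps,K]$ and $\|V\|_{C^2}\le Ce^{Y^2/8}M_k^{7/2}\le K$. Finally, \eqref{Comm} and \eqref{Res} give
\[
|(\Rc(U_k),V)|+\sum_j|(JV,X_j)|\le L^C\tau_k^{-c}\le\delta^2 .
\]
Thus (S2) holds and the candidate is ready, a contradiction.

\emph{Case 2: $|\nabla U_k|\le C(1+|y|)$ on $B_{Y/4}$.} Then a subsequence converges smoothly to a shrinker with $E=\lim_{t\to T}F_{z_0}(t)\ge c_*$. Suppose that it is not $\eps$-stable. If the candidates are mild, they are ready by Lemma \ref{Field}(b). If they are not, then $K\to\infty$, and they are ready by Lemma \ref{Field}(a) and \eqref{Res}. Both are impossible, so the limit is $\eps$-stable. By Lemma \ref{Almost}, $U(\cdot,\tau_k)$ has the same limit.
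\end{proof}

\subsection{The type I bound}

We keep the subsequence from Lemma \ref{One}. By Proposition \ref{Stable}, $\lim_{t\to T}F_{z_0}(t)\le1.97$. By continuity in $z$ and \eqref{Mono}, we have $F_z(t)\le1.99$ for $z$ near $z_0$ and $t$ near $T$. So Lemma \ref{Iso} gives $r_1,Y_1>0$ with
\begin{equation}\label{Outer}
|\nabla U(y,\tau)|\le C/|y|\le M_0\qquad\text{for }Y_1\le|y|\le r_1e^{\tau/2}.
\end{equation}
In particular, $x_0$ is isolated among the singular points. Put
\[
g(\tau)=\sup\{|\nabla U(y,\tau)|:|y|\le r_1e^{\tau/2}\}.
\]

\begin{lemma}\label{All}
We have $\limsup_{\tau\to\infty}g(\tau)\le M_0$. Every sequence of times tending to infinity has a subsequence along which $U$ converges in $C^1_{\rm loc}$ to an $\eps$-stable shrinker.
\end{lemma}

\begin{proof}
By Lemmas \ref{Almost} and \ref{One}, Proposition \ref{Stable} and \eqref{Outer}, we have $g\le M_0+o(1)$ on $[\tau_k-L,\tau_k]$. Let $\tau_k'\ge\tau_k$ be any times such that $g\le2M_0$ on $[\tau_k-L,\tau_k']$. We claim that $U(\cdot,\tau_k')$ subconverges to an $\eps$-stable shrinker.

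By Lemma \ref{Slow}, it subconverges in $C^1_{\rm loc}$ to a shrinker $U_\infty$ with $|\nabla U_\infty|\le2M_0$ and $E\ge c_*$. Let $r'=e^{-\tau_k'/2}$, $R_0=\sqrt{\log K_0}$ and $\mathcal Z=B_{3R_0/2}\times[\tau_k'-5,\tau_k']$.

Suppose that a shrinker move of scale $\la$ meets $\mathcal Z$. By \eqref{Compare}, its scale and its distance from $x_0$ are at most $L(r')^Cr'$. Let $t_-$ be the time at which its own $\tau$ equals $-1$. Then $t_-$ lies in the period where $g\le2M_0$. Also $T-t_-\ge(e-1)\la^2$, because the move starts before $T$. Hence
\begin{equation}\label{Mild}
|\nabla v(y,-1)|\le2M_0\sqrt{e/(e-1)}<3M_0\qquad\text{for }|y|\le\la^{-1/2}.
\end{equation}
So the move is mild. Now \eqref{Compare} gives $\la\simeq r'$, and Lemma \ref{Mark} gives a lower bound on the dissipation which is independent of $k$. Since $\Dc_{z_0}$ is finite, this is impossible for large $k$.

Thus only bubble moves act on $\mathcal Z$. As before, their controls tend to zero with all spatial derivatives. So the convergence is smooth on $B_{5R_0/4}$, for $\tau\in[\tau_k'-4,\tau_k']$. Choose a shrinker candidate near $z_0$ as in the proof of Lemma \ref{One}. It is mild. If $U_\infty$ were not $\eps$-stable, this candidate would be ready by Lemma \ref{Field}(b), and would become a move that meets $\mathcal Z$. This proves the claim.

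By the claim, Proposition \ref{Stable} and \eqref{Outer}, we have $g(\tau_k')\le M_0+o(1)$. So for large $k$ there is no first time after $\tau_k$ at which $g=2M_0$. The claim therefore applies to arbitrary sequences, after passing to a subsequence, and both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{Th1}}

By Proposition \ref{Size}, $\|H\|_*\le\eps$. If $T=\infty$, then $\nabla u$ is bounded near $\Kc$. So there are finitely many moves, and $H$ is a control.

Let $T<\infty$. The set of singular points is compact and, by \eqref{Outer}, discrete. Hence it is finite, and Lemma \ref{All} gives (2). Near each singular point,
\begin{equation}\label{TypeI}
|\nabla u(x,t)|\le C\big(|x-x_0|+\sqrt{T-t}\big)^{-1}.
\end{equation}

We show that there are finitely many moves. Otherwise, moves of one kind, with scales $\la\to0$, accumulate at a singular point $z_0$.

Suppose they are shrinker moves. They are eventually mild, as in \eqref{Mild}. By \eqref{Ball} and \eqref{TypeI}, the slice $\tau=-1$ of each region contains a point with $|x-x_0|\lesssim\la\simeq\sqrt{T-t}$. By Lemma \ref{Mark}, each move then produces a fixed amount of dissipation, at times tending to $T$. This is impossible.

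Suppose they are bubble moves. The lower energy bound on $B_6$ and \eqref{TypeI} place their centers within parabolic distance $C\la$ of $z_0$. By Lemma \ref{All}, the rescalings of $u$ about $z_0$ by $\la$ subconverge to the flow of a shrinker. Since $m(0)\to0$ and $R\to\infty$, this flow is static on a time interval. So $X_0=0$, which is also impossible.

Hence $H$ is a control. By \eqref{Ball}, the closure of the region of a move contains no singular point. This proves (1). Parabolic estimates now upgrade the convergence in Lemma \ref{All} to $C^\infty_{\rm loc}$, and Proposition \ref{Stable} completes the proof of (3). \qed

\subsection{Proof of Theorem \ref{Th2}}

Part (a) follows from Theorem \ref{Th1}, because by Proposition \ref{Stable} there is no $\eps$-stable shrinker for $n\ge5$ and $\eps\le\frac1{100}$.

For (b), suppose that $T=\infty$. Since $u_0$ has finite energy, \eqref{Mono} gives $F_z(t)\le Ct^{-1/2}+\eps_*^2$ for all $z$ with $t_z>t$. So for large $t$, $r^{-1}\int_{B_r(x)}|\nabla u(t)|^2$ is bounded by an absolute multiple of $\eps_*^2$, for all $x$ and $r$. By Poincar\'e's inequality, the mollifications of $u(t)$ at all scales $r\in(0,\infty)$ stay close to $\Sp^3$. Their projections onto $\Sp^3$ form a homotopy, fixed at spatial infinity, from $u(t)$ to a constant. This contradicts the conservation of the degree. \qed

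\appendix

\section{Proof of Lemma \ref{Iso}}\label{App}

The bubble is extracted by the method of Lin \cite{Lin}; see also \cite{LWbook}. Scale to $r=1$. Suppose that the lemma fails for a sequence of solutions with $c_1\to0$, at points $(x_k,t_k)$. Put $z_k=(x_k,T)$, and rotate so that $x_k-x_0$ is the third coordinate vector.

By Lemma \ref{Ereg}(a), $F_{z_k}\ge c_*/2$ up to time $T-o(1)$. By the pigeonhole principle, we can choose $\varrho_k\to0$ arbitrarily slowly with
\[
(\Dc_{z_k}+\Cc_{z_k})([T-4\varrho_k^2,T-\varrho_k^2])\to0 .
\]
Rescale about $z_k$ by $\varrho_k$. If $\varrho_k\to0$ slowly enough, then $W_{z_k}$, $W_{z_0}$ and $H$ tend to zero in $L^2_{\rm loc}(\R^3\times[-4,-1])$. Since $W_{z_k}-W_{z_0}=\partial_3u/(2s\varrho_k)$, so does $\partial_3u$. By \eqref{Axis}, the same holds for $(x_1^2+x_2^2)^{1/2}|\nabla u|$, and hence for $\partial_tu$.

For test functions $\phi$ we have the identities
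\begin{equation}\label{Inv}
\begin{aligned}
\frac d{dt}\int|\nabla u|^2\phi&=-2\int\partial_tu\cdot\big(\phi(\partial_tu-H)+\nabla\phi\cdot\nabla u\big),\\
\int|\nabla u|^2\partial_3\phi&=2\int\partial_3u\cdot\big(\phi(\partial_tu-H)+\nabla\phi\cdot\nabla u\big).
\end{aligned}
\end{equation}
They show that the energy measures subconverge, uniformly in $t$, to a measure independent of $t$ and $x_3$. This measure is $\vartheta$ times length on the $x_3$-axis, and $\vartheta/(4\pi)\ge c_*/2$.

By the weak $L^1$ inequality, we can choose $(\xi_k,s_k)\in[-1,1]\times[-3,-2]$ at which the local parabolic maximal function of
\[
(x_3,t)\mapsto\int_{x_1^2+x_2^2\le1}\big(|\partial_3u|^2+|\partial_tu|^2+|H|^2\big)\,dx_1dx_2
\]
tends to zero. Let $\eps'=\min(\eps_0/2,c_*)$. Let $\la_k$ be the least radius for which some ball centered in the disc $\{x_1^2+x_2^2\le\frac14,\ x_3=\xi_k\}$ has energy $\eps'\la_k$ at time $s_k$. Then $\la_k\to0$. By Lemma \ref{Ereg}(b), the centers of these balls approach the axis.

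Rescale about these centers by $\la_k$. By the choice of $(\xi_k,s_k)$, again $\partial_3u$, $\partial_tu$ and $H$ tend to zero in $L^2_{\rm loc}$. By \eqref{Inv}, the limiting energy measure is independent of $t$ and $x_3$. It therefore gives mass at most $\eps'$ to every open unit ball.

By Lemma \ref{Ereg}(b), the rescaled maps converge in $C^1_{\rm loc}$ to a harmonic map $w(x_1,x_2)$. It is nonconstant, and it has finite energy by \eqref{Morrey}. By \cite{SaU} it extends to a harmonic map $\Sp^2\to\Sp^n$. This is a branched minimal sphere, so its area is at least $4\pi$ and $\int_{\R^2}|\nabla w|^2\ge8\pi$. For $w$, viewed as a map on $\R^3$, the functional $F$ tends to $\frac1{4\pi}\int_{\R^2}|\nabla w|^2\ge2$ at large scales. By Fatou's lemma, this contradicts $F_z\le1.99$. \qed

\end{document}
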